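\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bV}{\mathbf V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The two-ends Furstenberg conjecture fails\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

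\begin{document}
\maketitle

\begin{abstract}
We disprove the two-ends Furstenberg conjecture of Wang and Wu in every dimension $n\ge3$. The conjecture predicts that tubes in all directions, with a two-ends shading of density $\lam$, cover volume at least about $\lam^{(n+1)/2}$. Our examples cover only about $\lam^{\lceil 3n^2/4\rceil/n}$. In $\R^3$ this exponent is $7/3$, and we prove that it is optimal for shadings cut out by fixed parallel slabs. For such shadings we find the sharp bound in $\R^3$ at every slab thickness.
\end{abstract}

\section{Introduction}

This paper concerns the Furstenberg set problem for lines with distinct directions. Its two-ends form is a theorem in the plane, and products of planar examples were expected to be extremal in higher dimensions. We show that they are not, and that the gap in the exponent grows linearly with the dimension.

\subsection{Background}

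\subsubsection{Furstenberg sets with distinct directions}

Let $0<s\le1$, and suppose that $E\subset\R^n$ meets some line of every direction in a set of Hausdorff dimension $s$. The problem, going back to Wolff \cite{Wolff} in the plane, is to bound $\dim E$ from below. The expected answer is
\begin{equation}\label{hausdorff}
\dim E\ge\frac{n-1}{2}+\frac{n+1}{2}s,
\end{equation}
which is the value given by lattice examples. Zhang \cite{Zhang} studied the discrete and prime-field models of this bound. For $n=2$, \eqref{hausdorff} was proved by Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS}. See \cite{CSWZ} for recent higher-dimensional results under a spread-out hypothesis.

When the directions need not be distinct, Gan \cite{Gan} showed that over prime fields the planar Furstenberg estimate determines the sharp estimates in all dimensions. That planar estimate has since been proved by Lewko \cite{Lewko} and by Miao and Xie \cite{MX}. The version with distinct directions is set aside in \cite[Remark 1.1]{Gan} as being harder than the Kakeya conjecture.

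The Kakeya conjecture was proved in $\R^3$ by Wang and Zahl \cite{WZ}. As reported in \cite{Kul}, a recent OpenAI manuscript on local smoothing settles it in all dimensions; we do not use that manuscript. It is therefore natural to return to the stronger problem.

\subsubsection{The two-ends conjecture}

Write points of $\R^n$ as $(u,x)\in\R\times\R^{n-1}$, and call $u$ the height. For $b\in\R^{n-1}$ and a slope $a\in[0,1]^{n-1}$, let $\ell(b,a)$ be the line $x=b+ua$. Its $\de$-tube is
\[T(\ell)=\{(u,x):0\le u\le1,\ |x-b-ua|\le\de\}.\]
A family $\cL$ of lines is \emph{direction-separated} if its slopes are $\de$-separated. It is \emph{complete} if it has exactly one line for each slope in $\de\Z^{n-1}\cap[0,1]^{n-1}$, and no others.

A \emph{shading} assigns a measurable set $Y(\ell)\subset T(\ell)$ to each $\ell\in\cL$. We always write
\[E=\bigcup_{\ell\in\cL}Y(\ell).\]
The shading is \emph{$\lam$-dense} if $|Y(\ell)|\ge\lam|T(\ell)|$ for every $\ell$. It is \emph{$(\e_1,\e_2)$-two-ends} if, for every $\ell$ and every interval $I$ of length $\de^{\e_1}$,
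\[|Y(\ell)\cap\{u\in I\}|\le\de^{\e_2}|Y(\ell)|.\]

\begin{conjecture}[Wang--Wu \cite{WW}]\label{conj}
There is a constant $C=C(n)$ with the following property. Let $\e>0$ and $0<\e_2<\e_1<1$. If $\cL$ is direction-separated and $Y$ is $\lam$-dense and $(\e_1,\e_2)$-two-ends, then
\[|E|\gtrsim_{\e,\e_1,\e_2}\de^{\e+C\e_1}\lam^{\frac{n-1}{2}}\sum_{\ell\in\cL}|Y(\ell)|.\]
\end{conjecture}

For a complete family, the conjecture says that $|E|$ is at least about $\lam^{(n+1)/2}$. With $\lam=\de^{1-s}$ this is the numerology of \eqref{hausdorff}. Without the two-ends condition, the corresponding bound is $\lam^n$, which is the Kakeya maximal estimate.

Wang and Wu proved Conjecture \ref{conj} for $n=2$. They showed that it implies Stein's restriction conjecture, and they used a weaker inequality in $\R^3$ to prove restriction estimates for $p>22/7$.

\subsection{Main results}

Throughout, $A\lesssim B$ means $A\le CB$, where $C$ depends only on $n$ and on any indicated subscripts. Norms of vectors are supremum norms. Our examples have the simplest possible two-ends shadings.

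\begin{definition}[Slab shading]
Let $P\ge1$ be an integer with $7P\lam\le1$. Let $J_1,\dots,J_P\subset[0,1]$ be intervals of length $\lam$ whose left endpoints are $\frac1{7P}$-separated. The associated \emph{$(P,\lam)$-slab shading} is
\[Y(\ell)=T(\ell)\cap\{u\in J_1\cup\dots\cup J_P\}.\]
\end{definition}

One should think of $P$ as a large constant or a tiny power of $1/\de$. Define the index
\[\bG(n)=\frac1n\Big\lceil\frac{3n^2}{4}\Big\rceil .\]
Thus $\bG(2)=\frac32$, $\bG(3)=\frac73$ and $\bG(4)=3$. The conjectured exponents in these dimensions are $\frac32$, $2$ and $\frac52$.

\begin{theorem}[Upper bound]\label{upper}
Let $n\ge2$, $0<\lam\le2^{-n}$, $0<\de\le\lam^{n-1}$ and $7P\lam\le1$. There is a complete family of lines in $\R^n$ with a $(P,\lam)$-slab shading such that
\[|E|\lesssim P^{n^3}\lam^{\bG(n)}.\]
\end{theorem}

\begin{corollary}\label{false}
Conjecture \ref{conj} is false for every $n\ge3$.
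\end{corollary}

\begin{proof}
Fix $0<\e_2<\e_1<\frac1{n-1}$. For small $\de$, apply Theorem \ref{upper} with $\lam=\de^{1/(n-1)}$ and $P=\lceil\de^{-\e_1}\rceil$. The shading is $\lam$-dense, and $\sum_\ell|Y(\ell)|\gtrsim\lam$. An interval of length $\de^{\e_1}$ meets $O(1)$ of the $J_j$, so the shading is $(\e_1,\e_2)$-two-ends. The conjecture would give
\[\de^{\e+(C+n^3)\e_1}\lesssim_{\e,\e_1,\e_2}\lam^{\bG(n)-\frac{n+1}2}\le\de^{\frac{n-2}{4(n-1)}}.\]
If $\e$ and $\e_1$ are small enough, this fails as $\de\to0$.
\end{proof}

Once the conjecture is gone, one wants to know what replaces it.

\begin{question}\label{ques}
How small can $|E|$ be for a complete family with a $(P,\lam)$-slab shading, when $P$ is large?
\end{question}

We answer this in $\R^3$ for all $\lam$, up to factors $\de^{\e}$. Put
\[\bV(\de,\lam)=\lam^2\max\{\lam,\de/\lam\}^{1/3}.\]

\begin{theorem}[Upper bound in $\R^3$]\label{upper3}
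For every $\e>0$ there is $C_\e$ such that the following holds. Let $\de\le\lam\le\frac18$ and $7P\lam\le1$. There is a complete family of lines in $\R^3$ with a $(P,\lam)$-slab shading such that
\[|E|\lesssim_\e P^{C_\e}\de^{-\e}\,\bV(\de,\lam).\]
\end{theorem}

\begin{theorem}[Lower bound in $\R^3$]\label{lower}
For every $\e>0$ there is $P_0$ such that the following holds. Let $\de\le\lam$ and $P\ge P_0$. Every direction-separated family $\cL$ in $\R^3$ with a $(P,\lam)$-slab shading satisfies
\[|E|\gtrsim_\e\de^{\e}\,\bV(\de,\lam)\cdot\de^2\#\cL .\]
\end{theorem}

In particular, Conjecture \ref{conj} fails in $\R^3$ at every density $\lam=\de^\tau$ with $0<\tau<1$.

\begin{remark}
We record what is not proved here.
\begin{enumerate}
\item We do not disprove \eqref{hausdorff}. A slab shading consists of a few solid segments, so it does not satisfy the Frostman condition with the exponent that matches its density. Our results show that the two-ends condition cannot substitute for that condition.
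\item The examples use at least two scales, and say nothing about the prime-field problem. They do not conflict with the restriction or Kakeya conjectures.
\item Theorem \ref{lower} requires the same slabs for all tubes. We do not know the optimal exponent for general two-ends shadings, and Question \ref{ques} remains open for $n\ge4$.
\end{enumerate}
\end{remark}

\begin{remark}
The closest earlier construction known to us is the $SL_2$ example of Katz and Zahl \cite{KZ1}, which lives over a ring with two scales. There too, the coarse tubes through a point lie in a plane that turns as the point moves. We also recall an example, attributed to A.~Cohen, against a variant of Conjecture \ref{conj} in which direction separation is weakened to the convex Wolff axioms. We have not been able to consult it, and do not know how it compares with ours.

Our lower bound uses the theorem of \cite{WZ} as a black box. The rest of its proof counts short paths of lines through a few slices, in the spirit of Katz and Tao \cite{KT} and of the planebrush argument \cite{KZ2}.
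\end{remark}

\subsection{Strategy of the proof}

We describe the example for $n=3$, $\lam=Q^{-1}$ and $\de=Q^{-2}$, where $Q=q^3$. For $z=(b,a)\in\R^2\times\R^2$, write $\pi_tz=b+ta$. After a projective change of the height, the slope of the line $z$ is $\pi_\om z$ with $\om=-1/q$. Its position in the $j$-th slab is $\pi_tz$ with $t=t_j+s$, where $t_j$ is a rational with denominator $P$ and $|s|\lesssim Q^{-1}$. We ignore powers of $P$.

We use the lines
\[z=\big((c_1,c_2),(c_0,c_1)\big)+Q^{-1}z',\]
where $c\in q^{-2}\Z^3$ and $z'=(b',a')$ are bounded, and the polynomial
\[G(t)=b_1'+t(b'_0+a'_1)+t^2a'_0\]
has coefficients in $q^{-1}\Z$. The slopes of each of the two parts are $Q^{-1}$-dense, so together they give every slope up to $\de$. For $(x_0,x_1)=\pi_tz$, put $\ga_1=c_1+t_jc_0$ and $\ga_2=c_2+2t_jc_1+t_j^2c_0$. Then
\[x_0=\ga_1+O(Q^{-1}),\qquad x_1+tx_0=\ga_2+2s\ga_1+Q^{-1}G(t_j)+O(Q^{-2}).\]
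The numbers $\ga_1,\ga_2,G(t_j)$ take about $q^2,q^2,q$ values. Hence the slice has area about $q^5Q^{-3}=\lam^{4/3}$, while the conjecture predicts $\lam$.

The key point is that the term $2s\ga_1$, which comes from moving across the slab, involves only a number that has already been counted. In $\R^n$ we use $n-1$ scales, and arrange the same cancellation to order $n-1$.

For the lower bound, the theorem of Wang and Zahl shows that tubes can overlap heavily inside a slab only by filling planks. Ramsey's theorem gives three slabs in which the planks along a typical line are all parallel or pairwise transverse, after rescaling. Parallel planks obey the conjectured bound. For transverse planks, we prove three geometric statements, one at each of three scales, and combine them by an entropy inequality.

\subsection{Structure of the paper}
Section \ref{sec2} collects notation and lemmas. Theorems \ref{upper} and \ref{upper3} are proved in Section \ref{sec3}. The proof of Theorem \ref{lower} occupies Sections \ref{sec4} and \ref{sec5}.

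\section{Preliminary}\label{sec2}

\subsection{Notation}

Put $d=n-1$, and index coordinates from $0$. For $z=(b,a)\in\R^d\times\R^d$, let $\pi_tz=b+ta$. For a polynomial $g=\sum_lg_lX^l$ and a vector $x$ with at least $1+\deg g$ coordinates, let $\ip gx=\sum_lg_lx_l$.

For $c=(c_0,\dots,c_d)\in\R^{d+1}$, define
\[z(c)=\big((c_1,\dots,c_d),(c_0,\dots,c_{d-1})\big).\]
Since $(\pi_tz(c))_l=c_{l+1}+tc_l$, we have
\begin{equation}\label{shift}
\ip{g}{\pi_tz(c)}=\ip{(X+t)g}{c}\qquad\text{whenever }\deg g\le d-1.
\end{equation}
For any $z\in\R^{2d}$, define
\[G_z(t)=\ip{(X+t)^{d-1}}{\pi_tz}.\]
This is a polynomial in $t$ of degree at most $d$, and it depends linearly on $z$.

In the constructions, $q\ge2$ is an integer and
\[Q=q^n,\qquad\om=-\frac1q,\qquad t_j=1+\frac{j-1}P\quad(1\le j\le P).\]

\subsection{Useful lemmas}

The first two lemmas are used for the upper bounds, and the last two for the lower bound.

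\begin{lemma}\label{height}
Let $7P\lam\le1$. Suppose that for each $A\in[0,1]^d$ we are given $z_A\in\R^{2d}$ with $\pi_\om z_A=A$. Suppose also that, whenever $|t-t_j|\le10\lam$ for some $j$, the $4\de$-neighborhood of $\{\pi_tz_A:A\in[0,1]^d\}$ has measure at most $v$. Then some complete family with a $(P,\lam)$-slab shading satisfies $|E|\le P\lam v$.
\end{lemma}

\begin{proof}
To $z_A=(b,a)$ attach the line $\ell(a,A)$, which has slope $A$. At height $u=1/(t-\om)$, its position is
\[a+u(b+\om a)=u\,\pi_tz_A.\]
Let $u_j=1/(t_j-\om)$ and $J_j=[u_j-\lam,u_j]$. The $u_j$ lie in $(\frac25,1)$ and are $\frac1{7P}$-separated. If $u\in J_j$, then $\frac14\le u\le1$, and $t=\om+1/u$ satisfies $|t-t_j|\le10\lam$. Take the lines with $A\in\de\Z^d\cap[0,1]^d$. Every slice of $E$ at such a height has measure at most $v$, and Fubini's theorem finishes the proof.
\end{proof}

The next lemma provides three kinds of digits in which a slope can be expanded.

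\begin{lemma}\label{digits}
Let $A\in\R^d$ with $|A|\le1$.
\begin{enumerate}
\item[\rm(I)] There is $c\in q^{-d}\Z^{d+1}$ with $|c|\le2$ and $|A-\pi_\om z(c)|\le Q^{-1}$.
\item[\rm(II)] There is $z\in\R^{2d}$ with $|z|\lesssim1$ and $|A-\pi_\om z|\le Q^{-1}$, such that all coefficients of $G_z$ lie in $q^{-1}\Z$.
\item[\rm(III)] There is $z\in q^{-1}\Z^{2d}$ with $|z|\le1$ and $|A-\pi_\om z|\le q^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(I) Choose integers $m_l$ with $|m_l|\le Q$ and $|QA_l-m_l|\le1$. Given an integer $e_d$, define $e_l=qe_{l+1}-m_l$ for $l=d-1,\dots,0$. Then
\[e_0=q^de_d-\sum_{l<d}q^lm_l,\]
so we may choose $e_d$ with $0\le e_0<q^d$. Since $|e_{l+1}|\le\frac12|e_l|+q^d$, every $e_l$ satisfies $|e_l|\le2q^d$. For $c=q^{-d}e$ we get $(\pi_\om z(c))_l=c_{l+1}-c_l/q=m_l/Q$.

(II) Let $y=\ip{(X+\om)^{d-1}}A$, so $|y|\lesssim1$. Choose $g_0,\dots,g_d\in q^{-1}\Z$ successively, so that
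\[\Big|y-\sum_{i\le r}g_i\om^i\Big|\le q^{-r-1}\qquad(0\le r\le d).\]
These numbers are bounded. Put $G(t)=\sum_ig_it^i$. Let $A'$ be obtained from $A$ by adding $G(\om)-y$ to its last coordinate. Then $|A-A'|\le Q^{-1}$ and $\ip{(X+\om)^{d-1}}{A'}=G(\om)$. Hence
\[\frac{G(t)-\ip{(X+t)^{d-1}}{A'}}{t-\om}\]
is a polynomial of degree at most $d-1$ with bounded coefficients. It therefore equals
\[\sum_{l=0}^{d-1}\binom{d-1}{l}t^{d-1-l}a_l=\ip{(X+t)^{d-1}}a\]
for some $a$ with $|a|\lesssim1$. Take $z=(A'-\om a,a)$. Then $\pi_tz=A'+(t-\om)a$, which gives $\pi_\om z=A'$ and $G_z=G$.

(III) Round $A$ toward zero to a vector $b\in q^{-1}\Z^d$. Then round $-q(A-b)$ toward zero to a vector $a\in q^{-1}\Z^d$, and take $z=(b,a)$.
\end{proof}

\begin{lemma}[Wang--Zahl]\label{WZlem}
Let $\ka>0$ and $0<\rho\le1$. Let $\mathbb T$ be a finite family, with repetitions allowed, of $\rho$-tubes of unit length in a ball of radius $O(1)$ in $\R^3$. Suppose that every convex set $K$ contains at most $\Delta\rho^{-2}|K|$ of them. Then
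\[\Big|\bigcup_{T\in\mathbb T}T\Big|\gtrsim_\ka\rho^{\ka}\Delta^{-1}\rho^2\#\mathbb T.\]
\end{lemma}

For $\Delta\le\rho^{-\eta}$, with $\eta=\eta(\ka)>0$, this is the main theorem of \cite{WZ}, in the form \cite[Theorem 1.1]{GWZ}. The general case follows by the usual random sampling. Indeed, we may assume $\#\mathbb T\ge\Delta\ge1$. Keep each tube with probability $1/\Delta$. Up to constants, only $\rho^{-O(1)}$ boxes $K$ need to be tested. So by Chernoff's inequality, some sample has $\gtrsim\#\mathbb T/\Delta$ tubes and satisfies the hypothesis with $O(\log(2/\rho))$ in place of $\Delta$.

We write $H$ for Shannon entropy and $I$ for mutual information. Logarithms have base $2$.

\begin{lemma}\label{entropy}
Let $W_1,W_2,W_3,\zeta,\zeta'$ be finitely valued random variables, and let $e\ge0$. Suppose that
\[\sum_{j=1}^3H(\zeta\mid W_j)\le H(\zeta)+e,\qquad H(\zeta'\mid W_i,W_j)\le e\quad(i\ne j).\]
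Then
\[\sum_{j=1}^3H(W_j)\ge H(W_1,W_2,W_3)+\tfrac12H(\zeta)+\tfrac12H(\zeta')-\tfrac52e.\]
\end{lemma}

\begin{proof}
Apply Han's inequality \cite{CT} conditionally on $\zeta'$. It gives
\begin{align*}
H(W_1,W_2,W_3)&\le H(\zeta')+\frac12\sum_{i<j}H(W_i,W_j\mid\zeta')\\
&\le\frac12\sum_{i<j}H(W_i,W_j)-\frac12H(\zeta')+\frac32e\\
&=\sum_jH(W_j)-\frac12\sum_{i<j}I(W_i;W_j)-\frac12H(\zeta')+\frac32e.
\end{align*}
On the other hand,
\[I(W_i;W_j)\ge I(W_i;\zeta)-I(W_i;\zeta\mid W_j)\ge H(\zeta)-H(\zeta\mid W_i)-H(\zeta\mid W_j).\]
Summing over the three pairs gives $\sum_{i<j}I(W_i;W_j)\ge H(\zeta)-2e$.
\end{proof}

\section{Two-ends problem: upper bound}\label{sec3}

\subsection{Proof of Theorem \ref{upper}}

Let $q=\lfloor\lam^{-1/n}\rfloor\ge2$ and $k=\lfloor n/2\rfloor$. Then $\lam\le Q^{-1}\lesssim\lam$ and $\de\le Q^{-d}$.

\medskip
\noindent\fbox{Step 1: the lines}

Let $A\in[0,1]^d$. Apply Lemma \ref{digits} to $A$, multiply the remainder by $Q$, and repeat. Use part (I) for the first $k$ steps and part (II) for the next $d-k$ steps. The final remainder $R$ has $|R|\le Q^{-d}$. We obtain
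\begin{equation}\label{zA}
z_A=\sum_{r=0}^{k-1}Q^{-r}z(c^{(r)})+\sum_{r=k}^{d-1}Q^{-r}z^{(r)}+(R,0),\qquad\pi_\om z_A=A.
\end{equation}
Put $c=\sum_{r<k}Q^{-r}c^{(r)}$, so that the first sum is $z(c)$.

\medskip
\noindent\fbox{Step 2: the data attached to a slice}

Fix $j$, and fix $t=t_j+s$ with $|s|\le10Q^{-1}$. Define $\ga_{m,r}$ and $g_{r,i}$ by
\[\ga_{m,r}=\ip{(X+t_j)^m}{c^{(r)}}\quad(0\le m\le d),\qquad G_{z^{(r)}}(t_j+y)=\sum_{i=0}^dg_{r,i}\,y^i.\]
All these numbers are $O(1)$. Since $t_j\in P^{-1}\Z$, we have $\ga_{m,r}\in P^{-d}q^{-d}\Z$ and $g_{r,i}\in P^{-d}q^{-1}\Z$.

The \emph{data} of $A$ are the numbers
\[\ga_{m,r}\quad\big(1\le m\le d,\ 0\le r<\min\{m,k\}\big),\qquad g_{r,i}\quad\big(r\ge k,\ i\ge0,\ r+i<d\big).\]
The two lists have lengths
\[N_1=\sum_{m=1}^d\min\{m,k\}=\sum_{i=1}^k(n-i),\qquad N_2=\sum_{i=1}^{d-k}i,\]
and $N_1+N_2=\binom n2$. So, as $A$ varies, the number of possible data is
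\begin{equation}\label{count}
\lesssim P^{d\binom n2}q^{dN_1+N_2}.
\end{equation}

\medskip
\noindent\fbox{Step 3: the data determine a small box}

Define polynomials in $X$ by
\[\phi_m=\frac{(X+t_j)^m-(-s)^m}{X+t}\quad(1\le m\le d-1),\qquad\phi_d=(X+t)^{d-1}.\]
The division is exact, because the numerator vanishes at $X=-t$. Each $\phi_m$ is monic of degree $m-1$ and has bounded coefficients. Hence the linear map $x\mapsto(\ip{\phi_m}x)_{m=1}^d$ is triangular with determinant $1$.

Let $x$ lie within $4\de$ of $\pi_tz_A$. For $1\le m\le d-1$, equations \eqref{shift} and \eqref{zA} give
\begin{align*}
\ip{\phi_m}x&=\ip{(X+t_j)^m-(-s)^m}{c}+O(Q^{-k})\\
&=\sum_{r<\min\{m,k\}}Q^{-r}\ga_{m,r}+O\big(Q^{-\min\{m,k\}}\big).
\end{align*}
For $m=d$ we keep both sums in \eqref{zA}:
\begin{align*}
\ip{\phi_d}x&=\ip{(X+t_j+s)^d}{c}+\sum_{r=k}^{d-1}Q^{-r}G_{z^{(r)}}(t_j+s)+O(Q^{-d})\\
&=\sum_{m=0}^d\sum_{r=0}^{k-1}\binom dms^{d-m}Q^{-r}\ga_{m,r}+\sum_{r=k}^{d-1}\sum_{i=0}^ds^iQ^{-r}g_{r,i}+O(Q^{-d}).
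\end{align*}
In the first double sum, the terms with $r\ge m$ are $O(Q^{-d})$. In the second, the terms with $r+i\ge d$ are $O(Q^{-d})$. Every other term is determined by the data, since $s$ is fixed.

Consequently, the data confine $x$ to a parallelepiped of volume
\begin{equation}\label{box}
\lesssim Q^{-d}\prod_{m=1}^{d-1}Q^{-\min\{m,k\}}=Q^{-(N_1+d-k)}.
\end{equation}

\medskip
\noindent\fbox{Step 4: the exponent}

Multiply \eqref{count} by \eqref{box}, and recall that $Q=q^{d+1}$. The $4\de$-neighborhood of $\{\pi_tz_A\}$ has measure $\lesssim P^{d\binom n2}q^{-N}$, where
\begin{align*}
N=N_1+n(d-k)-N_2&=\sum_{i=1}^k(n-i)+\sum_{i=k+1}^{n-1}i\\
&=\sum_{i=1}^{n-1}\max\{i,n-i\}=n(n-1)-\Big\lfloor\frac{n^2}4\Big\rfloor.
\end{align*}
Thus $N=n(\bG(n)-1)$, and $q^{-N}\lesssim\lam^{\bG(n)-1}$. Since $1+d\binom n2\le n^3$, Lemma \ref{height} gives $|E|\lesssim P^{n^3}\lam^{\bG(n)}$. \qed

\subsection{Proof of Theorem \ref{upper3}}

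If $\lam\ge\de^{1/2}$, then $\bV(\de,\lam)=\lam^{7/3}$ and Theorem \ref{upper} applies. Suppose that $\de\le\lam<\de^{1/2}$. We insert digits of type (III) between those of types (I) and (II).

Let $q=\lceil\de^{-\e/3}\rceil$ and $Q=q^3$. Let $k\ge0$ be the largest integer with $Q^{-k}\ge\de/\lam$. Let $h$ be the largest integer with
\[\Lambda:=Q^{-k}q^{-2h}\ge\lam.\]
We have $h\ge0$, because $\lam\le\de/\lam$. Put $\rho=\Lambda Q^{-k}$. Then
\[\rho\ge\de,\qquad\Lambda^2\le\rho,\qquad\Lambda\le q^2\lam,\qquad q^{-k}\le q(\de/\lam)^{1/3},\qquad3k+2h\le3/\e.\]
Expand each $A\in[0,1]^2$ with $k$ digits of type (I), then $h$ of type (III), then $k$ of type (II). This gives $z_A$ with $\pi_\om z_A=A$ and
\[z_A=\sum_{r<k}Q^{-r}z(c^{(r)})+Q^{-k}\sum_{i<h}q^{-2i}w^{(i)}+\Lambda\sum_{r<k}Q^{-r}z^{(r)}+O(\rho).\]

Fix $t=t_j+s$ with $|s|\le10\Lambda$, and define $\ga_{m,r}$ as before. If $x$ lies within $4\de$ of $\pi_tz_A$, then
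\begin{align*}
x_0={}&\sum_{r<k}Q^{-r}\ga_{1,r}+Q^{-k}\sum_{i<h}q^{-2i}(\pi_{t_j}w^{(i)})_0+O(\Lambda),\\
x_1+tx_0={}&\sum_{r<k}Q^{-r}(\ga_{2,r}+2s\ga_{1,r})+Q^{-k}\sum_{i<h}q^{-2i}G_{w^{(i)}}(t_j)\\
&+\Lambda\sum_{r<k}Q^{-r}G_{z^{(r)}}(t_j)+O(\rho).
\end{align*}
In the second formula, the discarded terms have size $O(s^2+|s|Q^{-k}+|s|\Lambda+\rho)=O(\rho)$.

Each of the $2k$ numbers $\ga_{1,r},\ga_{2,r}$ takes $O(P^2q^2)$ values. Each of the other $2h+k$ numbers in the main terms takes $O(P^2q)$ values. So the $4\de$-neighborhood of $\{\pi_tz_A\}$ has measure
\[\lesssim_\e P^{6/\e}q^{5k+2h}\Lambda\rho=P^{6/\e}\Lambda q^{-k}\le P^{6/\e}q^3\lam(\de/\lam)^{1/3}.\]
Since $q^3\lesssim\de^{-\e}$, Lemma \ref{height} completes the proof. \qed

\section{Two-ends problem: lower bound I}\label{sec4}

We now prove Theorem \ref{lower}. From here on, $z=(b,a)\in\R^4$ stands for the line $\ell(b,a)$, so $\pi_uz$ is its position at height $u$.

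Fix a small $\ka>0$, and let $P_0$ be large in terms of $\ka$. By keeping $P_0$ evenly spread slabs, we may assume that $P=P_0$ and that the left endpoints $u_j$ of the $J_j$ are $\gtrsim1/P_0$-separated. We may also assume that $\de$ is small in terms of $\ka$, since otherwise a single tube gives the result. In particular,
\[|u_i-u_j|\ge\de^\ka\qquad(i\ne j).\]
Constants in $O(\ka)$ are absolute. Define $M$ by
\[|E|=\lam\de^2\#\cL/M.\]
It suffices to prove
\begin{equation}\label{goal}
M\le\de^{-O(\ka)}\lam^{-1}\min\{\lam^{-1},\lam/\de\}^{1/3}.
\end{equation}
This section reduces \eqref{goal} to a statement about three partitions of $\cL$.

\subsection{Finding planks}

\begin{definition}
Let $C\subset\R^2$ be a rectangle centered at the origin. A set $W\subset\cL$ is a \emph{$j$-cell of shape $C$} if all $z=(b,a)$ and $z'=(b',a')$ in $W$ satisfy
\[\pi_{u_j}(z-z')\in C,\qquad\lam(a-a')\in C.\]
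\end{definition}

\begin{lemma}\label{cell}
Fix $j$. Every $\cL'\subset\cL$ with $\#\cL'\ge\#\cL/(2P)$ contains a $j$-cell $W$ whose shape $C$ has side lengths between $\de$ and $O(\lam)$, and which satisfies
\[\#W\ge\de^{2\ka}M|C|\de^{-2}.\]
\end{lemma}

\begin{proof}
Let $Y_j(\ell)=T(\ell)\cap\{u\in J_j\}$. Group the lines of $\cL'$ according to the square of a $\lam$-grid that contains $\pi_{u_j}z$. The unions of the $Y_j(\ell)$ over different groups have bounded overlap.

Let $\Delta$ be the maximum of $\lam\de^2\#W/|K|$, where $W$ is a nonempty subset of a single group and $K$ is the convex hull of $\bigcup_{\ell\in W}Y_j(\ell)$. After dilation by $1/\lam$, each $Y_j(\ell)$ is comparable to a unit tube of radius $\de/\lam$. Applying Lemma \ref{WZlem} to each group and summing, we get
\[|E|\gtrsim_\ka\de^\ka\Delta^{-1}\lam\de^2\#\cL'.\]
Hence $\Delta\gtrsim_\ka\de^\ka M$. Let $W$ and $K$ attain the maximum.

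Let $K^0$, $K^{1/2}$ and $K^1$ be the slices of $K$ at the bottom, middle and top of the slab. By convexity,
\[|K|\gtrsim\lam|K^{1/2}|,\qquad\tfrac12(K^0+K^1)\subset K^{1/2}.\]
So $K^0-K^0$ and $K^1-K^1$ both lie in $2(K^{1/2}-K^{1/2})$. Choose a rectangle $C\supset4(K^{1/2}-K^{1/2})$, centered at the origin, with $|C|\lesssim|K^{1/2}|$ and diameter $O(\lam)$. Its sides have length at least $\de$. Since $\lam a=\pi_{u_j+\lam}z-\pi_{u_j}z$, the set $W$ is a $j$-cell of shape $C$. Finally,
\[\#W=\frac{\Delta|K|}{\lam\de^2}\gtrsim_\ka\de^\ka M|C|\de^{-2}.\qedhere\]
\end{proof}

For each $j$, use Lemma \ref{cell} to remove cells from $\cL$ until fewer than $\#\cL/(2P)$ lines remain. The cells removed for a given $j$ are disjoint. At least half of the lines $z\in\cL$ belong to a removed $j$-cell $W_j(z)$ for every $j$. We consider only these lines.

\subsection{Choosing three slabs}

\textit{First pigeonholing.} For each cell, round twice the side lengths of its shape up to integer powers of $\de^\ka$. Call the results $\al_1\le\al_2$. Then
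\[\de\le\al_1\le\al_2\le\de^{-2\ka}\lam.\]
Also record whether the long side has slope at most $1$ in absolute value. This sorts the cells into $O(\ka^{-2})$ classes. For each line $z$, at least $\gtrsim\ka^2P$ of the cells $W_j(z)$ lie in one class.

After exchanging the two coordinates if necessary, the shape of every cell in that class is contained in a parallelogram
\begin{equation}\label{para}
\{x:|x_0|\le\al_2,\ |x_1-\si x_0|\le\al_1\},\qquad|\si|\le1.
\end{equation}
Here $\si$ is the slope of the long side. Let $\si_j$ denote this slope for $W_j(z)$.

\medskip
\textit{Second pigeonholing.} Color each pair $\{i,j\}$ of these indices by the smallest number
\[\theta\in\{\de^{-l\ka}\al_1/\al_2:l=0,1,2,\dots\}\]
with $\theta\ge|\si_i-\si_j|$. There are $O(1/\ka)$ colors. If $P_0$ is large enough, Ramsey's theorem gives three indices whose pairs all have the same color $\theta$. Note that $\theta\le2\de^{-\ka}$.

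\medskip
\textit{Third pigeonholing.} The class, the triple and the color range over $O_\ka(1)$ possibilities. So they are the same for all lines in some $\cL_1\subset\cL$ with $\#\cL_1\gtrsim_\ka\#\cL$. Rename the three indices $1,2,3$.

\medskip
From now on, $z$ is a uniformly random element of $\cL_1$, and $W_j=W_j(z)$. For real numbers, write $A\preceq B$ if $A\le B+O(\ka)\log(1/\de)$.

The cells of the chosen class are disjoint for fixed $j$, and each contains at least $\de^{O(\ka)}M\al_1\al_2\de^{-2}$ lines of $\cL$. This bounds the number of values of $W_j$. Since $H(z)=\log\#\cL_1$, we obtain
\begin{equation}\label{fiber0}
H(z\mid W_j)\succeq\log\big(M\al_1\al_2\de^{-2}\big)\qquad(j=1,2,3).
\end{equation}

\subsection{Rescaling}

Put
\[R=\frac{\al_2}\lam,\qquad\mu=\frac{\al_1}{\al_2\theta}\le1,\qquad L=\log\frac1\lam,\qquad B=\log\frac1\mu,\qquad N=\log\frac{R^2\theta}{\de^2}.\]
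Then
\begin{equation}\label{Bbound}
\log(\al_1\al_2\de^{-2})=N-2L-B,\qquad B\preceq\log(\lam/\de).
\end{equation}
Let $\bar\si$ be a multiple of $\theta$ nearest to $\si_1$, so $|\bar\si|\le2$. Define
\[\Phi(x_0,x_1)=\Big(\frac{x_0}R,\frac{x_1-\bar\si x_0}{R\theta}\Big),\qquad\tilde z=(\Phi b,\Phi a),\qquad\tilde\si_j=\frac{\si_j-\bar\si}\theta.\]
We have $|\tilde\si_j|\le2$. Let $\nu_j(x)=x_1-\tilde\si_jx_0$.

Suppose that two lines have the same $\bar\si$ and the same $W_j$. Let $(b^*,a^*)$ be the difference of their rescaled coordinates, and let $x^*=b^*+u_ja^*$. By \eqref{para},
\begin{equation}\label{confine}
|x^*|\lesssim\lam,\qquad|\nu_j(x^*)|\le\lam\mu,\qquad|a^*|\lesssim1,\qquad|\nu_j(a^*)|\le\mu.
\end{equation}

Let $U$ be the random variable that records the following:
\begin{enumerate}
\item the number $\bar\si$;
\item the cube of the unit grid that contains $\tilde z$;
\item for $i=1,2,3$, the interval of the $\frac14\de^\ka$-grid that contains $\tilde\si_i$.
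\end{enumerate}
Given $W_j$, there are $O(1)$ choices for $\bar\si$. By \eqref{confine}, there are then $O(1)$ choices for the cube. There are $O(\de^{-3\ka})$ choices for the intervals. Thus $H(U\mid W_j)\preceq0$, and \eqref{fiber0} and \eqref{Bbound} give
\begin{equation}\label{fiber}
H(z\mid W_j,U)\succeq\log M+N-2L-B.
\end{equation}

For $\xi\ge0$, let $z_\xi$ be the cube of the $2^{-\xi}$-grid that contains $\tilde z$. Given $U$ and $z_\xi$, the slope $a$ lies in the image of an $R2^{-\xi}\times R\theta2^{-\xi}$ rectangle under a bounded shear. If $\xi\le L+B$, then $R\theta2^{-\xi}\ge\al_1\ge\de$ and $R2^{-\xi}\gtrsim\de^{1+\ka}$. Direction separation therefore gives
\begin{equation}\label{direction}
H(z\mid z_\xi,U)\preceq N-2\xi\qquad(0\le\xi\le L+B).
\end{equation}
This is the only place where direction separation is used in the main argument.

\section{Two-ends problem: lower bound II}\label{sec5}

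In this section, every entropy is conditioned on $U$, and we omit $U$ from the notation. Put $\mathcal H=H(z)$. Given $U$, both $W_j$ and $z_\xi$ are functions of $z$. So \eqref{fiber} and \eqref{direction} become
\begin{equation}\label{inputs}
\log M\preceq2L+B+(\mathcal H-N)-H(W_j),\qquad H(z_\xi)\succeq(\mathcal H-N)+2\xi.
\end{equation}
Taking $\xi=0$ in \eqref{direction} also gives $\mathcal H\preceq N$.

We say that some variables \emph{locate} a quantity within $r$ if they confine it to a ball of radius $\de^{-O(\ka)}r$. By \eqref{confine}, $W_j$ locates $\pi_{u_j}\tilde z$ within $\lam$. Since the heights are $\de^\ka$-separated, any two of the $W_j$ locate $\tilde z$ within $\lam$.

\medskip
\noindent\fbox{Case 1: $\theta=\al_1/\al_2$}

Here $B=0$. The last observation gives
\[H(W_1)+H(W_2)\succeq H(z_L)\succeq\mathcal H-N+2L.\]
Averaging \eqref{inputs} over $j=1,2$ yields
\[\log M\preceq L+\tfrac12(\mathcal H-N)\preceq L.\]
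This implies \eqref{goal}.

\medskip
\noindent\fbox{Case 2: $\theta>\al_1/\al_2$}

By the minimality of $\theta$, we have $|\tilde\si_i-\tilde\si_j|\ge\de^\ka$ for $i\ne j$. Put
\[m=\min\{L,B\},\qquad m'=\max\{L,B\}.\]
We need one estimate at each of the scales $2^{-m}$, $2^{-m'}$ and $2^{-m-m'}=\lam\mu$.

\begin{lemma}\label{three}
In Case 2, the following hold.
\begin{enumerate}
\item[\rm(a)] $\sum_{j=1}^3H(z_m\mid W_j)\preceq H(z_m)$.
\item[\rm(b)] $H(z_{m'}\mid W_i,W_j)\preceq0$ for $i\ne j$.
\item[\rm(c)] $H(z_{m+m'}\mid W_1,W_2,W_3)\preceq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{confine}, $W_j$ locates $\nu_j(\Phi a)$ within $\mu$, and $\nu_j(\pi_{u_j}\tilde z)$ within $\lam\mu$. Consequently,
\begin{equation}\label{strip}
W_j\text{ locates }\nu_j(\pi_u\tilde z)\text{ within }\mu\text{ for every }u\in[0,1].
\end{equation}

(a) Let $y$ be the square of the $2^{-m}$-grid that contains $\pi_{u_2}\tilde z$. Since $\mu\le2^{-m}$, \eqref{strip} shows that $W_1$ confines $y$ to a strip of slope $\tilde\si_1$ and width $\de^{-O(\ka)}2^{-m}$. The same holds for $W_3$, with slope $\tilde\si_3$.

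Let $W_3'$ be conditionally independent of $W_1$ given $(y,U)$, and such that $(y,U,W_3')$ has the law of $(y,U,W_3)$. The variable $U$ fixes each slope up to $\frac14\de^\ka$. So the strips given by $W_1$ and $W_3'$ have slopes differing by at least $\frac12\de^\ka$. It follows that $H(y\mid W_1,W_3')\preceq0$. By conditional independence,
\[H(y)\preceq I(y;W_1,W_3')\le I(y;W_1)+I(y;W_3).\]
Equivalently,
\begin{equation}\label{twostrips}
H(y\mid W_1)+H(y\mid W_3)\preceq H(y).
\end{equation}
We also have $\lam\le2^{-m}$. Hence, for $j=1,3$, the pair $(y,W_j)$ locates $\tilde z$ within $2^{-m}$, and so
\[H(z_m\mid W_j)\preceq H(y\mid W_j)\qquad(j=1,3).\]
Finally, each of $W_2$ and $z_m$ leaves only $O(1)$ possibilities for $y$. Therefore
\[H(z_m\mid W_2)\preceq H(z_m\mid y)\preceq H(z_m)-H(y).\]
Adding these three inequalities and using \eqref{twostrips} proves (a).

(b) We already know that $(W_i,W_j)$ locates $\tilde z$ within $\lam$. The forms $\nu_i$ and $\nu_j$ are $\de^\ka$-transverse. So by \eqref{strip}, the pair also locates $\pi_0\tilde z$ and $\pi_1\tilde z$, and hence $\tilde z$, within $\mu$. Since $2^{-m'}=\min\{\lam,\mu\}$, this proves (b).

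(c) The three cells locate the three numbers $\nu_j(\pi_{u_j}\tilde z)$ within $\lam\mu$. To see that these linear forms are quantitatively independent, identify $v=(b,a)\in\R^4$ with the function
\[f_v(\si,u)=(b_1-\si b_0)+u(a_1-\si a_0).\]
The $j$-th form is evaluation at $(\tilde\si_j,u_j)$. Let $\{i,j,l\}=\{1,2,3\}$. The function $(\si-\tilde\si_j)(u-u_l)$ is of the form $f_v$ with $|v|\lesssim1$. It vanishes at the $j$-th and $l$-th points, and has absolute value at least $\de^{2\ka}$ at the $i$-th.

Thus the map $\R^4\to\R^3$ given by the three forms has a right inverse of norm $O(\de^{-2\ka})$. The three cells therefore confine $\tilde z$ to the $\de^{-O(\ka)}\lam\mu$-neighborhood of a line in $\R^4$. By the proof of (b), they also locate $\tilde z$ within $2^{-m'}$. The resulting region meets at most $\de^{-O(\ka)}2^m$ cubes of side $\lam\mu=2^{-m-m'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
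It remains to finish Case 2. Apply Lemma \ref{entropy}, for each value of $U$, with $\zeta=z_m$ and $\zeta'=z_{m'}$. Its hypotheses are parts (a) and (b) of Lemma \ref{three}, whose proofs hold with uniform errors for each value of $U$. Part (c) gives $H(W_1,W_2,W_3)\succeq H(z_{m+m'})-m$. Using the second inequality in \eqref{inputs}, we obtain
\begin{align*}
\sum_{j=1}^3H(W_j)&\succeq H(z_{m+m'})-m+\tfrac12H(z_m)+\tfrac12H(z_{m'})\\
&\succeq2(\mathcal H-N)+3m'+2m.
\end{align*}
Now average the first inequality in \eqref{inputs} over $j$. Since $L+B=m+m'$ and $\mathcal H\preceq N$,
\[\log M\preceq2L+B+\tfrac13(\mathcal H-N)-m'-\tfrac23m\preceq L+\tfrac13m.\]
We have $m\le L$, and $m\le B\preceq\log(\lam/\de)$ by \eqref{Bbound}. This proves \eqref{goal}. Taking $\ka$ to be a sufficiently small multiple of $\e$ completes the proof.
\end{proof}

\end{document}
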